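\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ahom}{\bar{\mathbf{a}}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\indc}{\boldsymbol{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\diag}{diag}

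\title{Gaussian fluctuations of the continuous solid-on-solid model\\ on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quantitative central limit theorem, on every graph of bounded degree, for the continuous solid-on-solid model and for other convex gradient models whose potentials have corners and flat pieces. No stationarity or ergodicity is needed: a linear statistic is nearly Gaussian as soon as it is nearly uncorrelated with each single gradient.
\end{abstract}

\section{Introduction}

Let $G$ be a finite graph whose edge set $E$ is oriented arbitrarily, and let $\partial$ be a set of vertices which meets every component of $G$ and contains no edge. We attach a convex function $V_e:\R\to\R$ to each edge and study the random surface $\phi$, vanishing on $\partial$, with law
\begin{equation}\label{e.mu}
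d\mu:=\frac1Z\exp\Bigl(-\sum_{e\in E}V_e(\nabla\phi(e))\Bigr)\,d\phi\,,
\end{equation}
where $Z$ is assumed finite. Boundary data and external fields are included in this form, since they only translate the $V_e$ and add linear functions to them. The choice $V_e=|\cdot|$ is the \emph{continuous solid-on-solid (SOS) model}.

We write $\av{\cdot}$ for the expectation under $\mu$, and set $\eta_e:=\nabla\phi(e)$ and $m_e:=\av{\eta_e}$. The second derivative $V_e''$ is a nonnegative measure. Our standing assumption is that, for some $\Lambda\geq1$, all degrees are at most $\Lambda$ and
\begin{equation}\label{e.H}
V_e''\bigl([s,s+1]\bigr)\leq\Lambda
\quad\text{and}\quad
V_e''\bigl([m_e-\Lambda,m_e+\Lambda]\bigr)\geq\Lambda^{-1}
\qquad\text{for all } e\in E,\ s\in\R\,.
\end{equation}
The first condition allows corners. The second asks only for some curvature near the mean slope. Our main result is a Lindeberg theorem for this class of models.

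\begin{theorem}[Normal approximation on arbitrary graphs]\label{t.main}
There exist $c,C>0$, depending only on $\Lambda$, such that the following holds. Let $X=\sum_e\theta_e\eta_e$ be a nonconstant linear statistic, let $\sigma^2$ be its variance, and let $\sigma_0^2$ be its variance when every $V_e(s)$ is replaced by $s^2/2$. Then $c\sigma_0^2\leq\sigma^2\leq C\sigma_0^2$, and
\begin{equation}\label{e.main}
d_{\mathrm{TV}}\Bigl(\frac{X-\av X}{\sigma},\,\mathcal N(0,1)\Bigr)
\leq C\exp\Bigl(-c\sqrt{\log_+(1/\iota)}\Bigr),
\qquad\text{where}\quad
\iota:=\max_{e\in E}\frac{|\cov(X,\eta_e)|}{\sigma}\,.
\end{equation}
\end{theorem}

For the SOS model, \eqref{e.H} says that the mean gradient of the surface is bounded. The condition on the mean slope is automatic in three situations:
\begin{itemize}
\item even potentials with zero boundary data, on any graph, where $m_e=0$ by symmetry; an example is $V_e(s)=\beta_e|s|^{p_e}$ with arbitrary $p_e\in[1,2]$ and arbitrary $\beta_e$ in a compact subset of $(0,\infty)$;
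\item translation-invariant, non-affine potentials on a torus, at any tilt;
\item potentials, such as $s^2+|s|$, whose curvature on every interval of length $2\Lambda$ is at least $\Lambda^{-1}$, with arbitrary boundary data and external fields.
\end{itemize}
Some smallness of $\iota$ is needed, since the SOS gradient along a pendant edge has the Laplace law. The degree bound is needed too: the height of one vertex joined to $k$ boundary vertices has the Laplace law, although $\iota=\sqrt2/k$.

On a transitive graph the hypothesis on $\iota$ follows from the classical condition on the coefficients. Thus weighted sums of gradients obey the central limit theorem just as if the gradients were independent.

\begin{theorem}[Transitive graphs]\label{t.trans}
Let $\Gamma$ be an infinite, connected, vertex-transitive graph. For each $n$, let $G_n$ consist of the edges of $\Gamma$ which meet a finite set $D_n$, the vertices outside $D_n$ being the boundary. Equip $G_n$ with any potentials satisfying \eqref{e.H}, with $\Lambda$ independent of $n$. Suppose that $X_n=\sum_e\theta_{n,e}\eta_e$, where
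\[
\sup_n\sum_e\theta_{n,e}^2<\infty\qquad\text{and}\qquad\max_e|\theta_{n,e}|\to0\,.
\]
Then $\max_e|\cov(X_n,\eta_e)|\to0$. In particular, if $\var X_n\to\sigma^2$, then $X_n-\av{X_n}$ converges in law to $\mathcal N(0,\sigma^2)$. The same holds if $G_n=(\Z/L_n\Z)^d$ with $L_n\to\infty$ and one vertex pinned.
\end{theorem}

For example, take $\theta_n$ to be the normalized electrical current from a vertex $x$ to the boundary. The theorem shows that, in any domain of $\Z^2$ and for any such potentials, the height $\phi(x)$ is asymptotically Gaussian as the distance from $x$ to the boundary tends to infinity.

We next describe all scaling limits in dimension $d\geq2$. For $R\in\N$ we consider one of two families of graphs:
\begin{itemize}
\item[(a)] $\cO\subset\R^d$ is a bounded Lipschitz domain, and $G_R$ consists of the edges of $\Z^d$ with an endpoint in $R\cO$; in this case $H:=H^1_0(\cO)$;
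\item[(b)] $\cO=\R^d$, and $G_R$ is a torus of side $L_R$ with $L_R/R\to\infty$; in this case $H$ is the space of functions with gradient in $L^2(\R^d)$, modulo constants.
\end{itemize}
For $\f\in C_c^\infty(\cO;\R^d)$, put
\[
F_R(\f):=R^{-d/2}\sum_{x}\sum_{i=1}^d\f_i\Bigl(\frac xR\Bigr)\bigl(\eta_{(x,x+e_i)}-m_{(x,x+e_i)}\bigr)\,.
\]

\begin{theorem}[Every scaling limit is a Gaussian free field]\label{t.GFF}
Equip each $G_R$ with any potentials satisfying \eqref{e.H}, with $\Lambda$ independent of $R$. Every sequence $R\to\infty$ has a subsequence along which the following holds. There is a measurable field $\ahom$ of symmetric matrices on $\cO$, with $c\leq\ahom\leq C$, such that each $F_R(\f)$ converges in law to a centered normal variable of variance
\[
\int_\cO\f\cdot\nabla w_\f\,,\qquad\text{where $w_\f\in H$ solves}\quad\nabla\cdot\ahom\nabla w_\f=\nabla\cdot\f\,.
\]
\end{theorem}

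Since the potentials may vary freely with $e$ and $R$, passing to a subsequence is unavoidable. For translation-invariant potentials it is not needed.

\begin{corollary}\label{c.tilt}
Let $V_1,\ldots,V_d$ be convex and not affine, with $\sup_sV_i''([s,s+1])<\infty$, and let $p\in\R^d$. Let $\mu_L$ be the law of $\eta$ on the torus of side $L$, with potential $V_i(p_i+\cdot)$ on the edges in direction $i$. The measures $\mu_L$ are tight. Under any of their limit points, the conclusion of Theorem~\ref{t.GFF} holds on $\R^d$ as $R\to\infty$, with a constant matrix $\ahom$.
\end{corollary}

Gradient models have long been expected to fluctuate like the Gaussian free field, whatever the details of the interaction \cite{BLL,She}. When $V''$ is bounded above and below, this was proved by Naddaf and Spencer \cite{NS}, who homogenized the equation of Helffer and Sj\"ostrand \cite{HS}. Their result was extended to nonzero tilt in \cite{GOS} and to bounded domains in \cite{Mi}. Conlon and Spencer \cite{CS} obtained quantitative Gaussian estimates when the two bounds on $V''$ are close to each other.

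The closest earlier work is that of Armstrong and Wu \cite{AW}, who established the scaling limit of the SOS model on $\Z^d$ at zero tilt. Following Brydges and Spencer \cite{BS}, they write the model as a Gaussian field among random conductances, and they homogenize the resulting degenerate equation by coarse-graining. Their statement, for the state obtained from tori, is the SOS case of Corollary~\ref{c.tilt} with $p=0$. Mixture representations also underlie the results on non-convex potentials of Biskup and Spohn \cite{BiSp} and of Buchholz, Cotar and Schweiger \cite{BCS}. These three papers treat a translation-invariant state of zero tilt on $\Z^d$, and they obtain the Gaussian limit from the ergodic theorem. Variance bounds for degenerate potentials were proved in \cite{BS,MP,Da,Sel}.

Theorem~\ref{t.main} shows that, for the SOS model, Gaussianity does not depend on homogenization. Symmetry is needed only to make the variance converge. The theorem can also be read as a statement in convex geometry, because $\mu$ is a linear section of a product of log-concave measures. Klartag \cite{K07} proved that most marginals of a log-concave measure are nearly Gaussian, and identified good directions explicitly for unconditional measures \cite{K09}. Here we identify good directions for these sections.

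There are three difficulties. The conductances $V_e''(\eta_e)$ in the Helffer--Sj\"ostrand equation are not bounded above, since for the SOS model they are Dirac masses. They are not bounded below, since they vanish almost everywhere. Finally, a general graph has no scales, so there is no elliptic regularity theory on it.

We deal with the first difficulty by showing that the conductances are bounded as quadratic forms, and can be mollified with a small error in that sense. For the second, we show that the equation is coercive outside an event of small probability. The contribution of that event is absorbed using the recently proved Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL}. For the third, we write the equation in the gradient variables, where it has a spectral gap, and prove a Meyers-type estimate in which $L^4$ is replaced by the Schatten class $S_4$. Orthogonal projections are contractions on $S_4$, so the geometry of the graph drops out.

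Several ingredients are borrowed. The use of Stein's method together with the operator norm of a Hessian is due to Chatterjee \cite{Cha}. The iteration is modeled on that of Meyers \cite{Mey}; see \cite{CS} for perturbative expansions in gradient models. The identification of $\ahom$ follows Murat and Tartar \cite{MT}, and Corollary~\ref{c.tilt} uses the subadditivity idea of \cite{DM}.

We do not treat hard-core or superquadratic potentials, or integer-valued surfaces. For the SOS model with general boundary data, the bound on the mean gradient remains a hypothesis. We do not expect the rate in \eqref{e.main} to be optimal.

Section~\ref{s.red} reduces Theorem~\ref{t.main} to a regularity estimate. Section~\ref{s.ell} contains the substitutes for uniform ellipticity. In Section~\ref{s.normal} we prove the regularity estimate and deduce Theorems~\ref{t.main} and~\ref{t.trans}. The scaling limits are treated in Section~\ref{s.scal}.

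\section{Reduction to an elliptic regularity problem}\label{s.red}

Here we set up the Helffer--Sj\"ostrand equation and explain which property of its solution implies normal approximation.

\subsection{Notation and smoothing}

Let $K\subset\R^E$ be the space of gradients of functions vanishing on $\partial$, and let $P$ be the orthogonal projection onto $K$. We regard $\mu$ as a log-concave measure on $K$, and denote its covariance operator by $\Sigma$. Replacing $\theta$ by $P\theta$ does not change $X=\theta\cdot\eta$, and $\sigma_0=|P\theta|$. We use $|\cdot|$ for Euclidean and Hilbert--Schmidt norms and $\|\cdot\|_p$ for $\ell^p$ norms. Until Section~\ref{s.scal}, the constants $c,C$ depend only on $\Lambda$.

For $F:K\to\R$, let $DF\in K$ be its gradient with respect to the Euclidean structure that $K$ inherits from $\R^E$. For $W:K\to\R^E$, the derivative $DW$ is the linear map from $K$ to $\R^E$ with rows $DW_e$. In both cases we set $\|W\|_{H^1}^2:=\av{|W|^2+|DW|^2}$.

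Fix a smooth, even probability density $k$ supported in $[-1,1]$, and let $k_\delta:=\delta^{-1}k(\cdot/\delta)$. The potentials $V_e*k_\eps(s)+\eps s^2$ dominate $V_e$ and converge to it as $\eps\to0$. By dominated convergence, the corresponding measures converge to $\mu$ in total variation, and so do all their moments. For small $\eps$ they satisfy \eqref{e.H} with $\Lambda+2$ in place of $\Lambda$. We may therefore assume that each $V_e$ is smooth, that $\inf V_e''>0$, and that all derivatives of order at least two are bounded. For a sequence of models, we let $\eps$ tend to zero sufficiently fast along the sequence. These qualitative assumptions will not enter any constant.

\subsection{The Helffer--Sj\"ostrand equation}

Write $\a_e:=V_e''(\eta_e)$, and let $\a$ act on $\R^E$ as a diagonal matrix. Let $\mathcal L$ and $S_t=e^{t\mathcal L}$ be the generator and semigroup of the diffusion on $K$
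\[
d\eta(t)=-P\bigl(V_e'(\eta_e(t))\bigr)_{e\in E}\,dt+\sqrt2\,dB(t)\,,
\]
which is reversible for $\mu$. They act on vector-valued functions componentwise. The derivative $J_t$ of $\eta(t)$ with respect to the initial condition solves $\dot J=-P\a J$. Since $\a\geq0$,
\begin{equation}\label{e.flow}
DS_tW(\eta)=\mathbf E_\eta\bigl[DW(\eta(t))\,J_t\bigr]\qquad\text{with}\qquad\|J_t\|_{\op}\leq1\,.
\end{equation}

For $W,W'\in H^1(\mu;\R^E)$, define
\[
\cE(W,W'):=\sum_{e\in E}\cE_e(W,W')\,,\qquad
\cE_e(W,W'):=\av{DW_e\cdot DW'_e+\a_eW_eW_e'}\,.
\]
Given $X=\theta\cdot\eta$, let $U:=D(-\mathcal L)^{-1}(X-\av X)$. Differentiation gives $-\mathcal LU+P\a U=P\theta$. Thus $U$ is the unique element of $H^1(\mu;K)$ such that
\begin{equation}\label{e.HS}
\cE(U,W)=\theta\cdot\av W\qquad\text{for all }W\in H^1(\mu;K)\,.
\end{equation}
Integration by parts gives $\cov(X,F)=\av{U\cdot DF}$. In particular,
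\begin{equation}\label{e.var}
u:=\av U=\Sigma P\theta=\bigl(\cov(X,\eta_e)\bigr)_{e\in E}\,,\qquad
\sigma^2=\theta\cdot u=\cE(U,U)=\max_{W}\bigl(2\theta\cdot\av W-\cE(W,W)\bigr),
\end{equation}
where the maximum is over $H^1(\mu;K)$.

Taking $F=g(X)$ yields $\cov(X,g(X))=\av{(\theta\cdot U)g'(X)}$. Stein's bound for the total variation distance \cite[Theorem 3.3.1]{NP} then gives
\begin{equation}\label{e.stein}
d_{\mathrm{TV}}\Bigl(\frac{X-\av X}\sigma,\mathcal N(0,1)\Bigr)\leq\frac2{\sigma^2}\bigl(\var(\theta\cdot U)\bigr)^{1/2}.
\end{equation}
Once we have a Poincar\'e inequality, it will suffice to show that $\|DU\|_{\op}$ is small. The energy identity controls only the Hilbert--Schmidt norm of $DU$, which is in general of the same order as $\sigma$.

\section{Ellipticity estimates}\label{s.ell}

The aim of this section is to show that $\cE_e$ is comparable to the $H^1$ norm, although $\a_e$ is bounded neither above nor below.

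The graph enters only in the following way. Fix $e\in E$ and an endpoint $x\notin\partial$ of $e$. Let $v:=\pm\nabla\indc_x\in K$, with the sign chosen so that $v_e=1$. We disintegrate $\mu$ along the lines parallel to $v$, and parametrize each line by $s=\eta_e$. On each line the conditional density is $\rho=e^{-h}$, where $h''$ is the sum of the $\a_{e'}$ over the edges $e'$ at $x$. Hence
\begin{equation}\label{e.line}
h''\geq V_e''\qquad\text{and}\qquad\int_s^{s+1}h''\leq\Lambda^2\quad\text{for all }s\,.
\end{equation}
The derivative of a function $F$ along the line satisfies $|F'|^2\leq\Lambda|DF|^2$.

\subsection{Upper bounds on the conductances}

For $\delta\in(0,1]$, let $\a_e^\delta:=(V_e''*k_\delta)(\eta_e)$. By \eqref{e.H},
\begin{equation}\label{e.moll}
0\leq\a_e^\delta\leq C\delta^{-1}\qquad\text{and}\qquad|(\a_e^\delta)'|\leq C\delta^{-2}\,.
\end{equation}

\begin{lemma}\label{l.upper}
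For all $F,\widetilde F\in H^1(\mu)$,
\[
\av{\a_eF^2}\leq C\|F\|_{H^1}^2\qquad\text{and}\qquad
\bigl|\av{(\a_e-\a_e^\delta)F\widetilde F}\bigr|\leq C\delta^{1/2}\|F\|_{H^1}\|\widetilde F\|_{H^1}\,.
\]
\end{lemma}

\begin{proof}
By density we may take $F$ and $\widetilde F$ smooth and compactly supported. We work on one line and set $q:=F\sqrt\rho$. An integration by parts gives $2\int h'FF'\rho=\int(h'^2-h'')F^2\rho$, and so
\[
\int q'^2=\int F'^2\rho-\frac14\int h'^2q^2+\frac12\int h''q^2\leq\int F'^2\rho+\frac12\int h''q^2\,.
\]
On a unit interval $I$ we have $\sup_Iq^2\leq\int_I(q^2+2|qq'|)$. Together with \eqref{e.line}, this gives $\int h''q^2\leq\int q'^2+C\int q^2$. Combining the two inequalities, we obtain
\begin{equation}\label{e.q}
\|q\|_{H^1(\R)}^2+\int h''F^2\rho\leq C\int(F^2+F'^2)\rho\,.
\end{equation}
Averaging over the lines proves the first assertion.

Let $\tilde q:=\widetilde F\sqrt\rho$ and $\psi:=q\tilde q$. Since $k$ is even,
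\[
\int(\a_e-\a_e^\delta)\psi=\int V_e''\,(\psi-k_\delta*\psi)\,.
\]
Let $I$ be a unit interval and $I'$ the concentric interval of length three. For $s\in I$,
\[
|\psi-k_\delta*\psi|(s)\leq\int_{s-\delta}^{s+\delta}|\psi'|\leq C\delta^{1/2}\|q\|_{H^1(I')}\|\tilde q\|_{H^1(I')}\,.
\]
We integrate against $V_e''$, sum over $I$ and average over the lines. The second assertion follows from \eqref{e.H}, \eqref{e.q} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Lower bounds and the Poincar\'e inequality}

\begin{lemma}\label{l.mean}
For every edge $e$, we have $\av{|\eta_e-m_e|}\leq6\Lambda$.
\end{lemma}

\begin{proof}
Let $e^{-g}$ be the density of $\eta_e$. Marginals of log-concave functions are log-concave \cite{BL}, so $g-V_e$ is convex. By \eqref{e.H}, $g'(m_e+\Lambda)-g'(m_e-\Lambda)\geq\Lambda^{-1}$. Replacing $\eta_e$ by $-\eta_e$ if necessary, we may assume that $g'\geq(2\Lambda)^{-1}$ on $[m_e+\Lambda,\infty)$. Then $(\eta_e-m_e-\Lambda)_+$ is stochastically dominated by an exponential variable of mean $2\Lambda$. Therefore $\av{|\eta_e-m_e|}=2\av{(\eta_e-m_e)_+}\leq6\Lambda$.
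\end{proof}

\begin{lemma}\label{l.good}
For each $\eps>0$ there is $C_\eps=C(\Lambda,\eps)$ with the following property. For each edge $e$ there is an event $\cG$, with $\mu(\cG)\geq1-\eps$, such that
\[
\av{\indc_\cG F^2}\leq C_\eps\av{\a_eF^2+|DF|^2}\qquad\text{for all }F\in H^1(\mu)\,.
\]
\end{lemma}

\begin{proof}
For $M\geq\Lambda$, let $\cG:=\{|\eta_e-m_e|\leq M,\ |h'(\eta_e)|\leq M\}$. On each line, $\int h'^2\rho=\int h''\rho\leq C$ by \eqref{e.q} with $F=1$. By this and Lemma~\ref{l.mean}, we can choose $M=M(\Lambda,\eps)$ so that $\mu(\cG)\geq1-\eps$.

Consider a line which meets $\cG$, and let $I:=[m_e-M,m_e+M]$. By \eqref{e.line}, $|h'|\leq CM$ on $I$, so $\sup_I\rho\leq C_\eps\inf_I\rho$. Since $\int_IV_e''\geq\Lambda^{-1}$,
\[
\sup_IF^2\leq2\inf_IF^2+4M\int_IF'^2\leq2\Lambda\int_IV_e''F^2+4M\int_IF'^2\,.
\]
Hence $\int_IF^2\rho\leq C_\eps\int(V_e''F^2+F'^2)\rho$. It remains to average over the lines.
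\end{proof}

To remove the event $\cG$ we use the following theorem, which settles the KLS conjecture. Another proof is given in \cite{Mil}.

\begin{theorem}[{\cite[Theorem 1.1]{BKL}}]\label{t.KLS}
There is a universal constant $C_0$ such that every log-concave probability measure $\nu$ on a Euclidean space, with covariance operator $\Sigma_\nu$, satisfies
\[
\var_\nu F\leq C_0\|\Sigma_\nu\|_{\op}\int|DF|^2\,d\nu\qquad\text{for all locally Lipschitz }F\in L^2(\nu)\,.
\]
\end{theorem}

\begin{proposition}\label{p.poincare}
We have $c\leq\Sigma\leq C$ on $K$. Moreover, there is $\gamma=\gamma(\Lambda)$ such that, for all $F\in H^1(\mu)$ and $e\in E$,
\begin{equation}\label{e.poincare}
\var F\leq\gamma\av{|DF|^2}\qquad\text{and}\qquad\|F\|_{H^1}^2\leq C\av{\a_eF^2+|DF|^2}\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda:=\|\Sigma\|_{\op}$, which is finite. Let $\eps\leq\frac12$ and let $\cG$ be as in Lemma~\ref{l.good}. We have
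\[
\av F\,\mu(\cG)=\av{\indc_\cG F}+\av{\indc_{\cG^c}(F-\av F)}\,.
\]
By the Cauchy--Schwarz inequality, Lemma~\ref{l.good} and Theorem~\ref{t.KLS},
\begin{equation}\label{e.boot}
\av F^2\leq8\av{\indc_\cG F^2}+8\eps\var F\leq(8C_\eps+8\eps C_0\lambda)\av{\a_eF^2+|DF|^2}\,.
\end{equation}
Now let $\theta\in K$ be a unit eigenvector of $\Sigma$ with eigenvalue $\lambda$, and let $U$ solve \eqref{e.HS}. By \eqref{e.var}, $|\av U|^2=\lambda^2$ and $\cE(U,U)=\lambda$. We apply \eqref{e.boot} with $F=U_e$ and sum over $e$, which gives
\[
\lambda\leq8C_\eps+8\eps C_0\lambda\,.
\]
The choice $\eps=(16C_0)^{-1}$ shows that $\lambda\leq C$. Both inequalities in \eqref{e.poincare} now follow from Theorem~\ref{t.KLS} and \eqref{e.boot}.

For the lower bound, take the constant field $W=t\theta$ in \eqref{e.var}, with $\theta\in K$. Since $\av{\a_e}\leq C$ by Lemma~\ref{l.upper}, we get $\sigma^2\geq(2t-Ct^2)|\theta|^2$ for every $t$.
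\end{proof}

We shall also need the Poincar\'e inequality in $L^4$. If $\av F=0$, then \eqref{e.poincare}, applied to $F^2$ and to $F$, gives $\av{F^4}\leq4\gamma\av{F^2|DF|^2}+\gamma^2\av{|DF|^2}^2$. Therefore
\begin{equation}\label{e.L4}
\av{F^4}\leq C\av{|DF|^4}\,.
\end{equation}

\section{Quantitative normal approximation}\label{s.normal}

We now prove the regularity estimate called for in Section~\ref{s.red}, and use it to obtain Theorems~\ref{t.main} and~\ref{t.trans}.

\subsection{A Meyers-type estimate}

\begin{proposition}\label{p.meyers}
Let $U$ solve \eqref{e.HS}, and suppose that $u=\av U\neq0$. Then
\[
\bigl\langle\|DU\|_{\op}^2\bigr\rangle^{1/2}\leq C|u|\exp\Bigl(-c\sqrt{\log(|u|/\|u\|_\infty)}\Bigr).
\]
\end{proposition}

\begin{proof}
We normalize $|u|=1$ and put $r:=\|u\|_\infty$. We shall approximate $U-u$ by an iteration which converges geometrically in the Hilbert--Schmidt norm, and whose first few terms are small in the Schatten norm.

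\smallskip
\emph{Step 1.} We rewrite the equation. Let $\cH$ be the space of $Y\in H^1(\mu;K)$ with $\av Y=0$, with inner product $(Y,Y')_\cH:=\sum_e\av{DY_e\cdot DY'_e}$. By \eqref{e.poincare}, its norm is equivalent to the $H^1$ norm. For $W\in H^1(\mu;K)$, define $TW$ and $T_\delta W$ in $\cH$ by requiring that
\[
(TW,Y)_\cH=\av{Y\cdot\a W}\quad\text{and}\quad(T_\delta W,Y)_\cH=\av{Y\cdot\a^\delta W}\qquad\text{for all }Y\in\cH\,.
\]
By Lemma~\ref{l.upper}, as operators from $H^1$ to $\cH$,
\[
\|T\|\leq C\qquad\text{and}\qquad\|T-T_\delta\|\leq C\delta^{1/2}\,.
\]
The restriction of $T$ to $\cH$ is self-adjoint and nonnegative. Fix $\kappa=\kappa(\Lambda)$ such that the spectrum of $1+T$ on $\cH$ lies in $[1,\kappa]$. Testing \eqref{e.HS} against $\cH$ shows that $Y_*:=U-u$ satisfies
\begin{equation}\label{e.fix}
Y_*+T(u+Y_*)=0\,.
\end{equation}
In particular $\|Y_*\|_\cH\leq\|Tu\|_\cH\leq C$.

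Since $T_\delta W=(-\mathcal L)^{-1}P(\a^\delta W-\av{\a^\delta W})$, we can truncate $T_\delta$ in time by setting
\begin{equation}\label{e.Ttilde}
\widetilde TW:=\int_0^{t}S_sP\bigl(\a^\delta W-\av{\a^\delta W}\bigr)\,ds=(1-S_t)T_\delta W\,,\qquad t:=\gamma\log\frac1\delta\,.
\end{equation}
By \eqref{e.poincare} and the spectral theorem, $S_t$ has norm at most $e^{-t/\gamma}=\delta$ on $\cH$. Hence we still have $\|T-\widetilde T\|\leq C\delta^{1/2}$ from $H^1$ to $\cH$.

\smallskip
\emph{Step 2.} We define the iteration and show that it approaches $Y_*$. Let $Y_0:=0$ and
\[
Y_{n+1}:=Y_n-\kappa^{-1}\bigl(Y_n+\widetilde T(u+Y_n)\bigr)\,.
\]
By \eqref{e.fix},
\[
Y_{n+1}-Y_*=\bigl(1-\kappa^{-1}(1+T)\bigr)(Y_n-Y_*)+\kappa^{-1}(T-\widetilde T)(u+Y_n)\,.
\]
Thus $d_n:=\|Y_n-Y_*\|_\cH$ satisfies $d_{n+1}\leq(1-\kappa^{-1})d_n+C\delta^{1/2}(1+d_n)$. If $\delta\leq\delta_0(\Lambda)$, it follows that $d_n\leq C(1-\frac1{2\kappa})^n+C\delta^{1/2}$. Therefore
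\begin{equation}\label{e.conv}
d_n\leq C\delta^{1/2}\qquad\text{for}\quad n:=\Bigl\lceil\kappa\log\frac1\delta\Bigr\rceil\,.
\end{equation}

\smallskip
\emph{Step 3.} We estimate the iterates in the Schatten norm $\|A\|_{S_4}:=(\operatorname{tr}(AA^{\mathsf T})^2)^{1/4}$. This norm dominates $\|A\|_{\op}$, and it does not increase when $A$ is multiplied on either side by a contraction. Define the seminorm
\[
[W]:=\bigl\langle\|DW\|_{S_4}^4\bigr\rangle^{1/4}.
\]
It is finite for each $Y_n$, because these are smooth with derivatives of polynomial growth. We have $[PW]\leq[W]$. By \eqref{e.flow}, Jensen's inequality and the invariance of $\mu$, we also have $[S_sW]\leq[W]$.

The diagonal entries of $DY(DY)^{\mathsf T}$ are the numbers $|DY_e|^2$, so $\sum_e|DY_e|^4\leq\|DY\|_{S_4}^4$. By \eqref{e.L4}, if $\av Y=0$ and $W=u+Y$, then
\[
\bigl\langle\|W\|_4^4\bigr\rangle^{1/4}\leq\|u\|_4+C[Y]\,.
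\]
Since $\a_e^\delta$ is a function of $\eta_e$ alone,
\[
D(\a^\delta W)=\a^\delta DY+\diag\bigl((\a_e^\delta)'W_e\bigr)\big|_K\,.
\]
The $S_4$ norm of a diagonal matrix is the $\ell^4$ norm of its diagonal. So \eqref{e.moll} gives $[\a^\delta W]\leq C\delta^{-2}(\|u\|_4+[Y])$. Inserting this in \eqref{e.Ttilde}, and decreasing $\delta_0$ if necessary, we get
\[
[\widetilde T(u+Y)]\leq Ct\delta^{-2}\bigl(\|u\|_4+[Y]\bigr)\leq\delta^{-3}\bigl(\|u\|_4+[Y]\bigr)\,.
\]
Thus $\|u\|_4+[Y_n]$ is multiplied by at most $1+\delta^{-3}\leq\delta^{-4}$ at each step. As $\|u\|_4\leq r^{1/2}$, we conclude that
\begin{equation}\label{e.S4}
[Y_n]\leq\delta^{-4n}r^{1/2}\,.
\end{equation}

\smallskip
\emph{Step 4.} We choose $\delta$. By \eqref{e.conv} and \eqref{e.S4}, for $\delta\leq\delta_0$,
\[
\bigl\langle\|DU\|_{\op}^2\bigr\rangle^{1/2}\leq d_n+[Y_n]\leq C\delta^{1/2}+\exp\bigl(C\log^2(1/\delta)\bigr)r^{1/2}\,.
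\]
Take $\log(1/\delta)=c\sqrt{\log(1/r)}$, with $c$ so small that the last term is at most $r^{1/4}$. This proves the proposition when $r$ is smaller than a constant. Otherwise it follows from the bound $\|Y_*\|_\cH\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We may assume that $\theta\in K$. By Proposition~\ref{p.poincare}, the quantities $\sigma$, $|u|$ and $\sigma_0=|\theta|$ are comparable. This proves the variance bounds. It also gives $\|u\|_\infty/|u|\leq C\iota$, because $\|u\|_\infty=\iota\sigma$. By \eqref{e.poincare},
\[
\var(\theta\cdot U)\leq\gamma\bigl\langle|(DU)^{\mathsf T}\theta|^2\bigr\rangle\leq\gamma|\theta|^2\bigl\langle\|DU\|_{\op}^2\bigr\rangle\,.
\]
Now \eqref{e.main} follows from \eqref{e.stein} and Proposition~\ref{p.meyers}.
\end{proof}

\subsection{Transitive graphs}

We call a sequence of vectors $\xi_n$ \emph{diffuse} if $\sup_n|\xi_n|<\infty$ and $\|\xi_n\|_\infty\to0$. By Proposition~\ref{p.meyers}, for any sequence of models and solutions of \eqref{e.HS},
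\begin{equation}\label{e.diffuse}
\av{U_n}\text{ is diffuse}\quad\Longrightarrow\quad\bigl\langle\|DU_n\|_{\op}^2\bigr\rangle\to0\,.
\end{equation}
We must show that $\Sigma_nP_n$ maps diffuse sequences to diffuse sequences. We first treat $P_n$.

\begin{lemma}\label{l.proj}
In the setting of Theorem~\ref{t.trans}, if $\xi_n$ is diffuse, then so is $P_n\xi_n$.
\end{lemma}

\begin{proof}
Extend all vectors by zero to the edges of $\Gamma$. If the lemma fails, then after applying automorphisms and passing to a subsequence, there is a fixed edge $e$ such that $|(P_n\xi_n)_e|$ is bounded away from zero. Write
\[
g_n:=P_n\indc_e=\nabla\psi_n\,,
\]
with $\psi_n$ supported in $D_n$. Then $|g_n|^2=g_n(e)\leq1$ and $(P_n\xi_n)_e=\xi_n\cdot g_n$. We may assume that $g_n$ converges weakly in $\ell^2$ to some $g$, and that $D_n$ converges pointwise to a set $D_\infty$. Since $\xi_n$ tends weakly to zero, we reach a contradiction if $g_n\to g$ strongly. So it suffices to show that $|g|^2=g(e)$.

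Let $K_\infty$ be the $\ell^2$ closure of the gradients of finitely supported functions on $D_\infty$. Each such gradient belongs to $K_n$ for large $n$. Hence $g\cdot\xi=\xi_e$ for all $\xi\in K_\infty$, and we need only check that $g\in K_\infty$.

If $D_\infty$ contains every vertex, this is clear, because $g_n\in K_\infty$. Otherwise $\psi_n$ eventually vanishes at a fixed vertex. It therefore converges pointwise to a function $\psi$ which vanishes off $D_\infty$ and has gradient $g$. The pointwise median of $0$, $\psi_n$ and $\psi$ has finite support contained in $D_\infty$. Its gradient is bounded on each edge by $|g_n|+|g|$, and it converges pointwise to $\psi$. Thus $g$ is a weak limit of elements of $K_\infty$, and so belongs to $K_\infty$.

For tori, we identify $G_n$ with a cube centered at $e$ and argue in the same way, with $D_\infty=\Z^d$. The limit $g$ is a curl-free element of $\ell^2$, and the Fourier transform shows that every such field lies in $K_\infty$.
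\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.trans}]
Let $Q_n:=\Sigma_n^{-1}$. We claim that $Q_nu_n$ is diffuse whenever $u_n\in K_n$ is diffuse. Let $U_n$ solve \eqref{e.HS} with $\theta=Q_nu_n$, so that $\av{U_n}=u_n$. Testing the equation with constant fields gives
\[
Q_nu_n=P_nj_n\,,\qquad\text{where}\quad j_n:=\av{\a U_n}\,.
\]
By Lemma~\ref{l.upper} and \eqref{e.poincare},
\[
|j_{n,e}|\leq C\|U_{n,e}\|_{H^1}\leq C|u_{n,e}|+C\bigl\langle\|DU_n\|_{\op}^2\bigr\rangle^{1/2}.
\]
The first inequality shows that $|j_n|$ is bounded. The second, with \eqref{e.diffuse}, shows that $\|j_n\|_\infty\to0$. The claim now follows from Lemma~\ref{l.proj}.

By Proposition~\ref{p.poincare}, the spectra of the $Q_n$ lie in a fixed compact subset of $(0,\infty)$. Hence $\Sigma_n$ can be approximated in operator norm, uniformly in $n$, by polynomials in $Q_n$. It follows that $\Sigma_n$ also preserves diffuseness. By Lemma~\ref{l.proj} and \eqref{e.var}, the vectors $(\cov(X_n,\eta_e))_e=\Sigma_nP_n\theta_n$ are diffuse. The convergence in law follows from Theorem~\ref{t.main} if $\sigma>0$, and is trivial if $\sigma=0$.
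\end{proof}

\section{Scaling limits}\label{s.scal}

By Theorem~\ref{t.trans}, the variables $F_R(\f)$ are asymptotically Gaussian, and it remains to identify their variance. We do this by a compensated compactness argument. The estimate \eqref{e.diffuse} allows us to localize the Helffer--Sj\"ostrand equation in space. Constants may now depend on $d$ and on the test functions.

\subsection{Convergence of the energy density}

We identify a vector $\xi\in\R^E$ with the vector field whose $i$th component equals $R^{d/2}\xi_{(x,x+e_i)}$ on the cell $R^{-1}(x+[0,1)^d)$. This is an isometry into $L^2$. In case (b), the torus is identified with a cube centered at the origin.

For $\f\in L^2(\cO;\R^d)$, extended by zero, let $\theta_R^\f\in\R^E$ be given by the cell averages of $\f$. This sequence is diffuse. For smooth $\f$, it differs from the coefficient vector of $F_R(\f)$ by $o(1)$ in $\ell^2$, which is negligible because $\Sigma\leq C$. Let $U_R^\f$ be the corresponding solution of \eqref{e.HS}, and set
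\[
u_R^\f:=\av{U_R^\f}\,,\qquad j_R^\f:=\av{\a U_R^\f}\,.
\]
By Theorem~\ref{t.trans} and \eqref{e.diffuse},
\begin{equation}\label{e.small}
\bigl\langle\|DU_R^\f\|_{\op}^2\bigr\rangle\to0\,.
\end{equation}
By Lemma~\ref{l.upper} and \eqref{e.poincare}, we have on each edge
\begin{equation}\label{e.local}
|u_{R,e}^\f|^2+|j_{R,e}^\f|^2\leq C\,\cE_e(U_R^\f,U_R^\f)\,.
\end{equation}
In particular, $\f\mapsto u_R^\f$ and $\f\mapsto j_R^\f$ are linear maps on $L^2$, bounded uniformly in $R$. We pass to a subsequence along which, for every $\f$,
\[
u_R^\f\rightharpoonup\nabla w_\f\quad\text{and}\quad j_R^\f\rightharpoonup J_\f\qquad\text{weakly in }L^2\,,
\]
for some $w_\f\in H$ and $J_\f\in L^2$. Since $Pj_R^\f=P\theta_R^\f$, and by \eqref{e.var},
\begin{equation}\label{e.limit}
\int_\cO(J_\f-\f)\cdot\nabla g=0\quad\text{for all }g\in H\,,\qquad\text{and}\qquad\var(\theta_R^\f\cdot\eta)\to\int_\cO\f\cdot\nabla w_\f\,.
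\end{equation}

For $\chi\in C_c^\infty(\cO)$ we write $\chi_R:=\chi(\cdot/R)$. On an edge, $\chi_R$ is evaluated at the initial vertex.

\begin{lemma}\label{l.divcurl}
For all $\f,\g\in L^2(\cO;\R^d)$ and $\chi\in C_c^\infty(\cO)$,
\[
\sum_e\chi_R(e)\,\cE_e(U_R^\f,U_R^\g)\to\int_\cO\chi\,J_\f\cdot\nabla w_\g\,.
\]
\end{lemma}

\begin{proof}
Let $B$ be an open cube containing the support of $\chi$. In case (a), we take $B$ to contain $\overline\cO$. Write $U_R^\g=\nabla\Psi$. In case (a), $\Psi$ vanishes outside $R\cO$. In case (b), we normalize $\Psi$ to have zero spatial average on $RB$. Let $\psi:=\av\Psi$. We first show that
\begin{equation}\label{e.determ}
R^{-2}\sum_{x\in RB}\|\Psi(x)-\psi(x)\|_{H^1}^2\to0\,.
\end{equation}

Let $\mathbf B:K\to\ell^2(RB)$ be the map which sends a gradient to $R^{-1}$ times its potential, normalized as above. Divide $RB$ into $M^d$ boxes of nearly equal sides, and project onto the functions which are constant on each box. By the discrete Poincar\'e inequality, this gives $\mathbf B=\mathbf B_1+\mathbf B_2$, where $\mathbf B_1$ has rank at most $M^d$ and norm at most $C$, and $\|\mathbf B_2\|_{\op}\leq C/M$. Therefore
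\[
R^{-2}\sum_{x\in RB}\av{|D\Psi(x)|^2}=\av{|\mathbf BDU_R^\g|^2}\leq CM^d\bigl\langle\|DU_R^\g\|_{\op}^2\bigr\rangle+CM^{-2}\av{|DU_R^\g|^2}\,.
\]
We let $R\to\infty$, using \eqref{e.small}, and then let $M\to\infty$. Together with \eqref{e.poincare}, this proves \eqref{e.determ}.

Now test the equation for $U_R^\f$ with $\nabla(\chi_R\Psi)$. On an edge $e=(x,y)$, this field equals
\[
\chi_R(x)\,U_{R,e}^\g+\Psi(y)\nabla\chi_R(e)\,.
\]
Since $|\nabla\chi_R|\leq C/R$, by \eqref{e.determ} we may replace $\Psi(y)$ by $\psi(y)$ at the cost of an error $o(1)$ in $H^1$. By Lemma~\ref{l.upper}, this error is negligible in $\cE$. We obtain
\[
\sum_e\chi_R(e)\,\cE_e(U_R^\f,U_R^\g)=\theta_R^\f\cdot\nabla(\chi_R\psi)-\sum_{e=(x,y)}j_{R,e}^\f\,\psi(y)\nabla\chi_R(e)+o(1)\,.
\]
By the discrete Rellich theorem, $R^{d/2-1}\psi(\lfloor R\,\cdot\rfloor)$ converges strongly in $L^2(B)$ to $w_\g$, normalized in the same way as $\Psi$. The right side therefore tends to
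\[
\int\f\cdot\nabla(\chi w_\g)-\int w_\g\,J_\f\cdot\nabla\chi\,.
\]
By \eqref{e.limit} we may replace $\f$ by $J_\f$ in the first integral, and the lemma follows.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{t.GFF}]
We combine Lemma~\ref{l.divcurl} with the symmetry of $\cE_e$, with \eqref{e.local}, and with weak lower semicontinuity. This shows that, almost everywhere in $\cO$,
\begin{equation}\label{e.pointwise}
J_\f\cdot\nabla w_\g=J_\g\cdot\nabla w_\f\qquad\text{and}\qquad|\nabla w_\f|^2+|J_\f|^2\leq C\,J_\f\cdot\nabla w_\f\,.
\end{equation}

Next we check that every element of $H$ has the form $w_\f$. Let $g\in H$ and $\f=\nabla g$. Testing $\theta_R^\f$ against discretized gradients of smooth, compactly supported functions gives $\liminf|P\theta_R^\f|\geq\|\nabla g\|_{L^2}$. Since $\Sigma\geq c$, \eqref{e.limit} yields
\[
\int_\cO\nabla g\cdot\nabla w_{\nabla g}\geq c\int_\cO|\nabla g|^2\,.
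\]
By the Lax--Milgram lemma, the map $g\mapsto w_{\nabla g}$ is onto $H$.

Let $\cO'$ be an open set with compact closure in $\cO$. Choose $\g^1,\ldots,\g^d$ such that $\nabla w_{\g^i}=e_i$ on $\cO'$, and define $\ahom_{ij}:=J_{\g^i}\cdot e_j$ on $\cO'$. The first relation in \eqref{e.pointwise} shows that $\ahom$ is symmetric and that $J_\f=\ahom\nabla w_\f$ on $\cO'$ for every $\f$. In particular, the definitions for different sets $\cO'$ are consistent. The second relation, applied to rational linear combinations of the $\g^i$, shows that $|q|^2+|\ahom q|^2\leq Cq\cdot\ahom q$ for all $q\in\R^d$. Hence $c\leq\ahom\leq C$.

By \eqref{e.limit}, $w_\f$ solves $\nabla\cdot\ahom\nabla w_\f=\nabla\cdot\f$, and the variance of $F_R(\f)$ has the stated limit. Theorem~\ref{t.trans} completes the proof.
\end{proof}

\subsection{Translation-invariant potentials}

\begin{proof}[Proof of Corollary~\ref{c.tilt}]
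The sum of $\eta$ along a straight cycle of the torus is zero, so translation invariance gives $m_e=0$. Thus \eqref{e.H} holds with $\Lambda$ independent of $L$. By Lemma~\ref{l.mean} the measures $\mu_L$ are tight, and by log-concavity each $\eta_e$ has moments bounded uniformly in $L$. Let $\mu$ be a limit point.

For each $R$, we can choose a torus so large that the law and variance of $F_R(\f)$ are within $1/R$ of those under $\mu$, for the first $R$ members of a countable dense family of test functions. Since $\Sigma\leq C$, Theorem~\ref{t.GFF} then applies under $\mu$ to all test functions. The limiting covariance determines the form $\int\nabla g\cdot\ahom\nabla g$ on $H$, and hence the symmetric field $\ahom$. This covariance is translation invariant, so $\ahom$ is constant.

Suppose that $\ahom$ and $\ahom'$ arise along sequences $R$ and $R'$. By symmetry, it suffices to prove that $\ahom'\leq\ahom$. Passing to subsequences, we may assume that $R'/R\to\infty$. We use the same torus, chosen sufficiently large, for both scales. The plan is to build a corrector at scale $R$ and use it in a test field at scale $R'$.

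\smallskip
\emph{Step 1.} We construct the corrector. Fix $\eps>0$. Let $\chi\in C_c^\infty((0,1)^d)$ take values in $[0,1]$ and equal $1$ outside a subset of the unit cube of measure $\eps$. Choose $\g^q$, linear in $q\in\R^d$, such that $\nabla w_{\g^q}=q$ near $[0,1]^d$ at scale $R$. Write $U_R^{\g^q}=\nabla\Psi^q$, normalized so that $R^{d/2}\Psi^q(x)-q\cdot x$ has zero spatial average on $[0,R)^d$. Set
\[
\Xi^q(x):=\chi_R(x)\bigl(R^{d/2}\Psi^q(x)-q\cdot x\bigr)\,.
\]
We also write $q$ for the edge field equal to $q_i$ in direction $i$. By \eqref{e.determ} and the Rellich theorem,
\[
q+\nabla\Xi^q=(1-\chi_R)q+\chi_RR^{d/2}U_R^{\g^q}+o(R^{d/2})|q|\qquad\text{in }H^1\,.
\]
Apply Lemma~\ref{l.divcurl} with $\chi^2$, and Lemma~\ref{l.upper} to the term $(1-\chi_R)q$. Summing over the edges with initial vertex in $[0,R)^d$, we find that
\begin{equation}\label{e.cell}
R^{-d}\sum_e\cE_e(q+\nabla\Xi^q,q+\nabla\Xi^q)\leq q\cdot\ahom q+\bigl(C\eps^{1/2}+o(1)\bigr)|q|^2\,.
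\end{equation}

\smallskip
\emph{Step 2.} We construct the test field. Let $g\in C_c^\infty(\R^d)$. For $z\in R\Z^d$, let $\Xi_z$ be the translate by $z$, in both the vertex and the configuration, of $\Xi^q$ with $q=\nabla g(z/R')$. Define
\[
W:=(R')^{-d/2}\,\nabla\Bigl(R'g(\cdot/R')+\sum_z\Xi_z\Bigr)\,.
\]
The $\Xi_z$ are supported in disjoint cubes. On each cube, the gradient of $R'g(\cdot/R')$ equals $\nabla g(z/R')+O(R/R')$. By \eqref{e.cell} and the translation invariance of the torus measure,
\[
\limsup\cE(W,W)\leq\int\nabla g\cdot\ahom\nabla g+C\eps^{1/2}\int|\nabla g|^2\,.
\]
In each direction, $\av{\nabla\Xi_z}$ sums to zero over its cube, and its mean square there is bounded. Hence $\theta_{R'}^\f\cdot\av W\to\int\f\cdot\nabla g$ for $\f\in C_c^\infty(\R^d;\R^d)$.

We insert $W$ in the variational formula \eqref{e.var} at scale $R'$, let $\eps\to0$, and maximize over $g$. In Fourier variables the result is
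\[
\int\frac{|\xi\cdot\widehat\f(\xi)|^2}{\xi\cdot\ahom'\xi}\,d\xi\geq\int\frac{|\xi\cdot\widehat\f(\xi)|^2}{\xi\cdot\ahom\xi}\,d\xi\qquad\text{for all }\f\,.
\]
This implies $\ahom'\leq\ahom$, as required.
\end{proof}

\end{document}
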